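\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\usepackage[parfill]{parskip}

\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ann}{\operatorname{ann}}
\newcommand{\sann}{\underline{\operatorname{ann}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\module}{\operatorname{mod}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\Lotimes}{\otimes^{\mathbf{L}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\epf}{\mathrm{epf}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
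\newtheorem{question}[theorem]{Question}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{chunk}[theorem]{}
\numberwithin{equation}{theorem}

\title[A uniform direct summand theorem]{Stable annihilators and a uniform direct summand theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The direct summand theorem says that a regular ring splits off from each of its finite extensions. How badly can this fail for a singular ring? We show that over a reduced quasi-excellent ring of finite Krull dimension, one fixed power of the ideal of the singular locus annihilates the obstruction for all finite extensions, and even for all proper covers. We also show that such a power consists of test elements for big Cohen-Macaulay algebras and modules over all completions of the ring at once. This solves the existence problem for test elements in mixed characteristic for excellent domains of finite Krull dimension. The proof bounds the stable annihilators of big Cohen-Macaulay modules and compares them with trace ideals.
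\end{abstract}

\maketitle

\section{Introduction}

Several of the homological conjectures in commutative algebra assert that an obstruction vanishes over regular rings. The best known is Hochster's \textit{direct summand conjecture}, which he proved for rings containing a field \cite{Ho73} and which Andr\'e proved in general \cite{An}. Bhatt extended it from finite covers to proper ones \cite{Bh18}.

\textbf{The direct summand theorem.} If $R$ is regular and $R \subseteq T$ is a module-finite extension, then some $R$-linear map $T \to R$ sends $1$ to $1$.

Over a singular ring, one looks instead for a single element which annihilates the obstruction for every $T$. In prime characteristic, this role is played by the \textit{test elements} of tight closure theory. Hochster and Huneke constructed them for reduced algebras essentially of finite type over an excellent local ring \cite{HH94}, and further classes of rings are treated in \cite{Sh,DEST}. These constructions depend on the Frobenius map. We are concerned with the same existence problem when there is no Frobenius map, so that tight closure is replaced by contraction from big Cohen-Macaulay algebras.

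In mixed characteristic, the closest result is due to Ma, Schwede, Tucker, Waldron and Witaszek \cite{MSTWW}. For a \textit{complete} normal local domain, they show that a power of the ideal of the singular locus consists of test elements for perfectoid big Cohen-Macaulay algebras. For schemes of finite type over a discrete valuation ring, there is a theory of test ideals which is compatible with localisation after a small perturbation \cite{BMP}. For a general excellent ring, the complete case gives one exponent for each prime ideal, with no bound as the prime varies. The recent proof of Huneke's uniformity conjectures \cite{MMRS} produces a uniform multiplier for the Brian\c{c}on-Skoda theorem in this generality. That multiplier concerns integral closures of powers of ideals rather than finite extensions or big Cohen-Macaulay algebras.

\begin{chunk}
\textbf{Our motivating question.} The existence problem takes the following form. Big Cohen-Macaulay modules and the condition of full support are defined in Section 2. Full support is automatic when $R$ is normal.

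\begin{question}\label{question}
Let $R$ be an excellent domain of finite Krull dimension and let $c$ be an element such that $R_c$ is regular. Is there a single integer $N$ with the following properties?
\begin{enumerate}
\item For every module-finite extension $R\subseteq T$, some $R$-linear map $T\to R$ sends $1$ to $c^N$.
\item For every prime $\q$, every big Cohen-Macaulay algebra $B$ with full support over $S=\widehat{R_\q}$ and every ideal $I$ of $S$, we have $c^N(IB\cap S)\subseteq I$.
\end{enumerate}
\end{question}

Two classical cases of the first part show what to expect.

\begin{example}
\textbf{Dimension one.} Here the normalisation $\overline R$ is a Dedekind domain, so it splits off from its finite extensions. Multiplying by an element of the conductor brings us back to $R$. Conversely, if $R\subseteq T\subseteq\overline R$, then every $R$-linear map $\varphi\colon T\to R$ is multiplication by $\varphi(1)$. Hence the elements that work for all $T$ are exactly those of the conductor. The same argument shows that no nonzero element works for a Noetherian domain whose normalisation is not finite, so some form of excellence is needed.
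\end{example}

\begin{example}
\textbf{Normal rings containing $\QQ$.} If $T$ is a domain, then the field trace divided by the degree splits $R\subseteq T$. In mixed characteristic the degree can be divisible by an arbitrarily large power of the residue characteristic, and this argument gives no bound.
\end{example}

We answer both parts of Question \ref{question} affirmatively, in every characteristic. In the theorems below, $R$ is a quasi-excellent ring of finite Krull dimension and $\s$ is the radical ideal defining its singular locus. Note that $R_c$ is regular if and only if $c\in\s$.
\end{chunk}

\begin{chunk}
\textbf{Stable annihilator ideals.} Our method comes from Esentepe's work on the Auslander-Reiten Conjecture \cite{Es}. There, a statement on the vanishing of Ext-modules is replaced by a statement on their annihilators. Since Matlis duality preserves annihilators, duality theorems can then move the \textit{stable annihilator} $\sann(M)$ of a maximal Cohen-Macaulay module to a cohomological degree where it can be computed.

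We apply this to the fact that big Cohen-Macaulay modules over a regular local ring have no higher Tor against modules of finite length. Duality moves the stable annihilator of such a module to degrees above the dimension, where the cohomology annihilators of Iyengar and Takahashi \cite{IT} can be brought to bear.

\begin{introtheorem}\label{A}
There is an integer $N$ such that $\s^N S\subseteq \sann_S(B)$ for every prime $\q$ of $R$ and every big Cohen-Macaulay module $B$ over $S=\widehat{R_\q}$.
\end{introtheorem}

For finitely generated modules over a Cohen-Macaulay local ring, bounds of this kind go back to Wang \cite{Wa} and Kimura \cite{Ki}. The uniformity in $\q$ rests on the strong generation theorems of Aoki \cite{Ao} and Dey, Lank and Takahashi \cite{DLT}, and on a theorem of Lyu on dualizing complexes \cite{Ly}.
\end{chunk}

\begin{chunk}
\textbf{Trace ideals.} Over a complete local ring, the test ideal of a module is its trace ideal \cite{PR}. For a canonical module over a generically Gorenstein ring, the trace ideal equals the stable annihilator \cite{DKT}. We prove a weaker comparison which needs no hypothesis on rank or finite generation: the stable annihilator is integral over the trace ideal (Proposition \ref{integral}). The uniform Brian\c{c}on-Skoda theorem of \cite{MMRS} then gives the main theorem of Section 3.

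\begin{introtheorem}\label{B}
Assume that $R$ is reduced. There is an integer $N$ such that $\s^NS\subseteq\tr_S(B)$ for every prime $\q$ of $R$ and every big Cohen-Macaulay module $B$ with full support over $S=\widehat{R_\q}$. If $B$ is an algebra, then $\s^N(IB\cap S)\subseteq I$ for every ideal $I$ of $S$.
\end{introtheorem}

Even for complete rings this goes beyond perfectoid algebras, since it covers all big Cohen-Macaulay modules and includes equal characteristic zero.
\end{chunk}

\begin{chunk}
\textbf{Direct summands.} In Section 4, we return from the completions to $R$ itself.

\begin{introtheorem}\label{C}
Assume that $R$ is reduced. There is an integer $N$ such that, for every $c\in\s^N$ and every proper surjective morphism $Y\to\Spec R$, multiplication by $c$ factors as
\[
R\longrightarrow \RG(Y,\OO_Y)\longrightarrow R
\]
in the derived category of $R$, the first arrow being the natural one. In particular, for every module-finite extension $R\subseteq T$, some $R$-linear map $T\to R$ sends $1$ to $c$.
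\end{introtheorem}

When $R$ is regular we have $\s=R$, and this is the statement of the derived direct summand theorem. We also obtain test elements for Heitmann's extended plus closure \cite{He}.

\begin{introtheorem}\label{D}
Assume that $R$ is a domain of characteristic zero whose Jacobson radical contains a prime number $p$. There is an integer $N$ such that $\s^N I^{\epf}\subseteq I$ for every ideal $I$ of $R$.
\end{introtheorem}
\end{chunk}

\section{Preliminaries}

In this section, we fix our conventions, compare stable annihilators with trace ideals, and state the theorems that we quote. Rings are commutative. The letters $R$ and $S$ denote Noetherian rings, while modules and algebras over them need not be finitely generated.

\begin{chunk}
\textbf{Definitions and conventions.} Throughout this section, $(S,\m)$ is a complete local ring of dimension $d$, and $E$ is the injective hull of its residue field. We write $(-)^\vee=\Hom_S(-,E)$. Since $E$ is an injective cogenerator, we have $\ann_S Y=\ann_S Y^\vee$ for every $S$-module $Y$. The integral closure of an ideal $I$ is denoted by $\overline I$. We will often use that
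\begin{equation}\label{product}
\ann Y'\cdot\ann Y''\subseteq\ann Y \quad\text{whenever } Y'\to Y\to Y'' \text{ is exact.}
\end{equation}

\begin{definition}
Let $M$ be an $S$-module.
\begin{enumerate}
\item We call $M$ \textit{big Cohen-Macaulay} if $H^i_\m(M)=0$ for $i<d$ and $H^d_\m(M)\neq0$.
\item We say that $M$ has \textit{full support} if $\Hom_S(M,S/P)\ne0$ for every minimal prime $P$ of $S$.
\item The \textit{trace ideal} $\tr_S(M)$ is the sum of the images of all $S$-linear maps $M\to S$.
\end{enumerate}
\end{definition}

If some system of parameters is a regular sequence on $M$ and $M\ne\m M$, then $M$ is big Cohen-Macaulay. So our definition includes the usual ones. Full support is a version of Hochster's notion of solidity \cite{Ho94}, and the first part of the next lemma is due to him.

\begin{lemma}\label{basic}
\leavevmode
\begin{enumerate}
\item If $S$ is a domain, then every big Cohen-Macaulay $S$-module has full support.
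\item If $B$ is an $S$-algebra and $c\in\tr_S(B)$, then some $S$-linear map $\varphi\colon B\to S$ satisfies $\varphi(1)=c$. Consequently, $c\,(IB\cap S)\subseteq I$ for every ideal $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first assertion, let $M$ be big Cohen-Macaulay and put $\omega=H^d_\m(S)^\vee$. Since $H^d_\m(M)\cong M\otimes_SH^d_\m(S)$, we have $\Hom_S(M,\omega)\cong H^d_\m(M)^\vee\neq0$. The module $\omega$ is finitely generated and torsion-free of rank one, so it embeds in $S$.

For the second, write $c=\sum_i\varphi_i(b_i)$ and put $\varphi(b)=\sum_i\varphi_i(b_ib)$. If $x\in IB\cap S$, then $cx=\varphi(x)\in I$.
\end{proof}

If $R$ is normal and quasi-excellent, then each $\widehat{R_\q}$ is a normal domain and the first assertion applies. If $R$ is an excellent domain, then $S=\widehat{R_\q}$ is equidimensional. In this case, a direct sum of big Cohen-Macaulay modules over the rings $S/P$, one for each minimal prime $P$, is big Cohen-Macaulay with full support.
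\end{chunk}

\begin{chunk}
\textbf{Stable annihilators.} Let $M$ be a finitely generated module over a Noetherian ring $R$. Its \textit{stable annihilator} $\sann_R(M)$ consists of the elements $r$ for which multiplication by $r$ on $M$ factors through a projective module. This ideal annihilates $\Tor_i^R(M,-)$ and $\Ext^i_R(M,-)$ for $i>0$. It commutes with localisation, and its vanishing locus is the set of primes at which $M$ is not free. It is also the common annihilator of the modules $\Ext_R^i(M,L)$ with $i>0$ and $L$ finitely generated; see \cite{DKT,Es}. Over a complete local ring, we use this last description for arbitrary modules.

\begin{definition}
For any $S$-module $M$, we put
\[
\sann_S(M)=\bigcap_{i>0}\ \bigcap_{L\in\module S}\ann_S\Ext^i_S(M,L),
\]
where $\module S$ is the category of finitely generated $S$-modules.
\end{definition}

\begin{lemma}\label{matlis}
Let $M$ be an $S$-module and $c\in S$. The following are equivalent.
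\begin{enumerate}
\item The element $c$ lies in $\sann_S(M)$.
\item We have $c\Tor_i^S(M,X)=0$ for all $i>0$ and all Artinian modules $X$.
\item We have $c\Tor_i^S(M,X)=0$ for all $i>0$ and all modules $X$ of finite length.
\end{enumerate}
\end{lemma}

\begin{proof}
For $L\in\module S$ we have $L\cong L^{\vee\vee}$, and hence $\Ext^i_S(M,L)\cong\Tor^S_i(M,L^\vee)^\vee$. Every Artinian module has the form $L^\vee$, and $(-)^\vee$ preserves annihilators. So (1) and (2) are equivalent. An Artinian module is the directed union of its submodules of finite length, and Tor commutes with directed unions. So (2) and (3) are equivalent.
\end{proof}

The next proposition links the two ideals of this paper.

\begin{proposition}\label{integral}
Let $M$ be an $S$-module and let $I$ be an $\m$-primary ideal containing $\tr_S(M)$.
\begin{enumerate}
\item We have $\sann_S(M)\cdot M\subseteq IM$.
\item If $M$ has full support, then $\sann_S(M)\subseteq\overline I$.
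\end{enumerate}
\end{proposition}

\begin{proof}
We first claim that if $u\in E$ is annihilated by $I$, then $y\otimes u=0$ in $M\otimes_SE$ for every $y\in M$. Since $\Hom_S(E,E)=S$, every linear map $M\otimes_SE\to E$ has the form $y'\otimes u'\mapsto\varphi(y')u'$ for some $\varphi\in\Hom_S(M,S)$. Such a map kills $y\otimes u$, because $\varphi(y)\in I$. As $E$ is a cogenerator, the claim follows.

Now $S/I$ has finite length, so there is an exact sequence
\[
0\to S/I\to E^{r}\to X\to0
\]
with $X$ Artinian. By the claim, the map $M\otimes_SS/I\to M\otimes_SE^r$ is zero. Therefore $M/IM$ is a quotient of $\Tor_1^S(M,X)$, and Lemma \ref{matlis} gives the first assertion.

For the second, let $c\in\sann_S(M)$ and let $P$ be a minimal prime of $S$. Choose a nonzero map $\psi\colon M\to S/P$. Its image $L$ is a nonzero ideal of the Noetherian domain $S/P$, so it is a finitely generated faithful $S/P$-module. The first assertion gives $cL\subseteq IL$. By the determinant trick, $c$ is integral over $I$ modulo $P$. This holds for every $P$, so $c\in\overline I$ by \cite[Proposition 1.1.5]{HS}.
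\end{proof}
\end{chunk}

\begin{chunk}\label{quoted}
\textbf{Results from the literature.} For $G\in\module R$, let $|G|_1$ consist of the direct summands of finite direct sums of copies of $G$. Inductively, let $|G|_\ell$ consist of the direct summands of extensions of two modules, one in $|G|_{\ell-1}$ and the other in $|G|_1$. We write $\Omega$ for a syzygy. For a domain $A$, we write $A^+$ for its integral closure in an algebraic closure of its fraction field. An \textit{alteration} is a proper, surjective, generically finite morphism of integral schemes.

In (F1)--(F4), the ring $R$ is quasi-excellent of finite Krull dimension.

\begin{enumerate}
\item[(F1)] There are $G\in\module R$ and integers $s,\ell$ such that $\Omega^sX\in|G|_\ell$ for every $X\in\module R$. This is \cite[Corollary 3.12]{DLT}, which builds on \cite{Ao}.
\item[(F2)] There is a faithfully flat \'etale map $R\to R'$ such that $R'$ has a dualizing complex \cite[Section 6]{Ly}.
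\item[(F3)] If $R$ is reduced, then there is an integer $k$ such that $\overline{I^{n}}\subseteq I^{n-k}$ for all ideals $I$ and all $n\ge k$ \cite[Main Application]{MMRS}.
\item[(F4)] If $R$ is a domain containing $\QQ$, then there is a proper birational morphism $X\to\Spec R$, with $X$ regular, which is an isomorphism over the regular locus \cite{Te}.
\item[(F5)] Let $S$ be a complete normal local domain of residue characteristic $p>0$. Let $\widehat{S^+}$ be the $p$-adic completion of $S^+$, which is $S^+$ itself if $pS=0$. Then some system of parameters of $S$ is a regular sequence on $\widehat{S^+}$, and $\widehat{S^+}$ is big Cohen-Macaulay. Moreover, for every alteration $Z\to\Spec S$, the map $S\to\widehat{S^+}$ factors through $S\to\RG(Z,\OO_Z)$ in the derived category of $S$. See \cite{HH92,Bh12} if $pS=0$, and \cite[Sections 3 and 5]{Bh20} otherwise.
\end{enumerate}
\end{chunk}

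\section{Big Cohen-Macaulay modules}

From now on, $R$ is a quasi-excellent ring of finite Krull dimension and $\s$ is the radical ideal defining its singular locus. If a finitely generated module $M$ is free at every regular prime, then $\sann_R(M)$ contains a power of $\s$. We apply this observation to finitely many modules, chosen once and for all.

\begin{chunk}
\textbf{Two uniform bounds.} The first bound holds for all modules, but only in large degrees. It is the argument of \cite{IT} which passes from strong generation to cohomology annihilators.

\begin{lemma}\label{large}
There are positive integers $a,n$ such that $\s^a\Tor^R_i(X,Y)=0$ for all $i>n$, all $X\in\module R$ and all $R$-modules $Y$.
\end{lemma}

\begin{proof}
Take $G,s,\ell$ as in (F1), and fix a positive integer $\delta\geq\dim R$. The module $\Omega^\delta G$ is free at every regular prime, so $\s^{a_0}\subseteq\sann_R(\Omega^\delta G)$ for some $a_0\ge1$. Hence $\s^{a_0}$ annihilates $\Tor_i^R(G,-)$ for $i>\delta$. By \eqref{product} and induction on $\ell$, the ideal $\s^{a_0\ell}$ annihilates $\Tor^R_i(M,-)$ for all $M\in|G|_\ell$ and $i>\delta$. Applying this to $M=\Omega^sX$, we may take $a=a_0\ell$ and $n=s+\delta$.
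\end{proof}

The second bound concerns only injective hulls, but it starts just above the height of the prime. For a prime $\q$, let $E(\q)$ be the injective hull of the residue field of $R_\q$.

\begin{lemma}\label{injective}
There is an integer $b$ such that $\s^b\Tor_i^{R_\q}(E(\q),X)=0$ for every prime $\q$, every $R_\q$-module $X$ of finite length and every $i>\dim R_\q$.
\end{lemma}

\begin{proof}
Let $R\to R'$ be as in (F2). The ideal $\s R'$ defines the singular locus of $R'$. Given $\q$, choose a prime $\q'$ of $R'$ lying over it. The map $R_\q\to R'_{\q'}$ is faithfully flat and its closed fibre is a field. So the two local rings have the same dimension, the module $X\otimes_{R_\q}R'_{\q'}$ has finite length, and $E(\q)\otimes_{R_\q}R'_{\q'}\cong E(\q')$. By flat base change for Tor, it suffices to prove the lemma for $R'$. Thus we may assume that $R$ has a dualizing complex $D$.

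We use homological indexing. Let $P$ be a complex of finitely generated free modules which is quasi-isomorphic to $D$, with $P_j=0$ for $j\ll0$. Put
\[
C_j=\operatorname{coker}(P_{j+1}\to P_j).
\]
If $\p$ is a regular prime, then $D_\p$ is isomorphic to a shift of $R_\p$. Hence $P_\p$ is the direct sum of a shift of $R_\p$ and a contractible complex of free modules, and every $(C_j)_\p$ is free. Only finitely many $j$ satisfy $H_j(D)\ne0$. So we can choose $b$ with $\s^b\subseteq\sann_R(C_j)$ for all of these $j$.

Now fix $\q$ and put $d=\dim R_\q$. Let $j$ be the largest integer with $H_j(D_\q)\neq0$. A normalised dualizing complex of $R_\q$ has its top homology in degree $d$, and its derived $\q$-torsion is $E(\q)$ placed in degree zero. Therefore $\RG_\q(D_\q)\cong E(\q)[j-d]$. Since $X$ has finite length, we have
\[
E(\q)[j-d]\Lotimes_{R_\q}X\cong D_\q\Lotimes_{R_\q}\RG_\q(X)\cong P_\q\otimes_{R_\q}X .
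\]
By the choice of $j$, the part of $P_\q$ in degrees at least $j$ is a free resolution of $(C_j)_\q$. Hence for $i>d$ we obtain
\[
\Tor_i^{R_\q}(E(\q),X)\cong H_{j+i-d}(P_\q\otimes_{R_\q}X)\cong\Tor^{R_\q}_{i-d}((C_j)_\q,X).
\]
The last module is annihilated by $\s^b$.
\end{proof}
\end{chunk}

\begin{chunk}
\textbf{The stable annihilator.} Taking injective hulls repeatedly carries us from the degrees of Lemma \ref{injective} up to those of Lemma \ref{large}. We keep the integers $a,b,n$ of these lemmas.

\begin{proposition}\label{torsion}
Let $\q$ be a prime of $R$ and let $(S,\m)$ be the completion of $R_\q$, of dimension $d$. Let $H$ be an $\m$-power torsion $S$-module and let $X$ be an $S$-module of finite length. Then $\s^{a+nb}\Tor^S_i(H,X)=0$ for all $i>d$.
\end{proposition}

\begin{proof}
The module $X$ has finite length over $R_\q$, and $X\cong X\otimes_{R_\q}S$. It is also the localisation of some $X_0\in\module R$. By flatness,
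\[
\Tor^S_i(Y,X)\cong\Tor_i^{R_\q}(Y,X)\cong\Tor_i^R(Y,X_0)
\]
for every $S$-module $Y$. So both lemmas apply to Tor over $S$.

Put $H_0=H$ and construct exact sequences
\[
0\to H_r\to I_r\to H_{r+1}\to0 \qquad (r\geq0),
\]
where $I_r$ is the injective hull of $H_r$. Inductively, each $H_r$ is $\m$-power torsion and each $I_r$ is a direct sum of copies of $E(\q)$. For $i>d$, we have exact sequences
\[
\Tor^S_{i+r+1}(H_{r+1},X)\to\Tor^S_{i+r}(H_r,X)\to\Tor^S_{i+r}(I_r,X),
\]
whose right-hand terms are annihilated by $\s^b$ by Lemma \ref{injective}. Since $i+n>n$, Lemma \ref{large} shows that $\s^a$ annihilates $\Tor^S_{i+n}(H_n,X)$. By \eqref{product} and descending induction on $r$, the ideal $\s^{a+(n-r)b}$ annihilates $\Tor^S_{i+r}(H_r,X)$ for $0\le r\le n$. The case $r=0$ is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $B$ be a big Cohen-Macaulay module over $(S,\m)$, and put $d=\dim S$. Then $\RG_\m(B)\cong H^d_\m(B)[-d]$. If $X$ has finite length, then $B\Lotimes_SX\cong\RG_\m(B)\Lotimes_SX$, and so
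\[
\Tor_i^S(B,X)\cong\Tor^S_{i+d}(H^d_\m(B),X).
\]
For $i>0$, the right-hand side is annihilated by $\s^{a+nb}$, by Proposition \ref{torsion}. Lemma \ref{matlis} gives $\s^{a+nb}S\subseteq\sann_S(B)$. The integers $a,b,n$ depend only on $R$.
\end{proof}

\begin{remark}
For a Cohen-Macaulay ring $R$, the ideal $\s$ in Theorem \ref{A} cannot be replaced by one with a smaller vanishing locus. Indeed, if $\q$ is a singular prime, then the $d$-th syzygy of the residue field of $S$ is maximal Cohen-Macaulay and not free. Its stable annihilator is therefore a proper ideal.
\end{remark}
\end{chunk}

\begin{chunk}
\textbf{The trace ideal.} We can now prove the main theorem of this section.

\begin{proof}[Proof of Theorem \ref{B}]
Let $N_0$ be the integer from Theorem \ref{A} and let $k$ be the integer from (F3). We show that $N=(k+1)N_0$ works. We may assume that $\tr_S(B)\neq S$.

Fix $t\ge1$ and put $I=\tr_S(B)+\m^t$. By Theorem \ref{A} and Proposition \ref{integral}, we have
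\[
\s^{N_0}S\subseteq\sann_S(B)\subseteq\overline I.
\]
Since $I$ is $\m$-primary, we have $I=I_0S$ for some ideal $I_0$ of $R$. Integral closure of ideals descends along faithfully flat maps and commutes with localisation \cite[Propositions 1.6.2 and 1.1.4]{HS}. Hence $\s^{N_0}R_\q\subseteq\overline{I_0}\,R_\q$. On the other hand, (F3) gives
\[
\bigl(\overline{I_0}\bigr)^{k+1}\subseteq\overline{I_0^{\,k+1}}\subseteq I_0.
\]
Therefore $\s^NS\subseteq I_0S=\tr_S(B)+\m^t$. This holds for every $t$, so Krull's intersection theorem gives $\s^NS\subseteq\tr_S(B)$. The assertion about algebras follows from Lemma \ref{basic}(2).
\end{proof}

Note that (F3) is applied to ideals of $R$, and never to a completion. This is why the exponent does not depend on $\q$.
\end{chunk}

\section{Direct summands}

In this section, $R$ is also assumed to be reduced.

\begin{chunk}\label{normalisation}
\textbf{Passing to the normalisation.} Since $R$ is quasi-excellent, its normalisation $\overline R$ is module-finite. It is a finite product of normal quasi-excellent domains of finite Krull dimension. The map $R\to\overline R$ is an isomorphism over the regular locus. Hence the conductor $\cc=\{r\in R: r\overline R\subseteq R\}$ contains a power of $\s$, and $\s\overline R$ is contained in the radical ideal defining the singular locus of $\overline R$.
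\end{chunk}

\begin{chunk}
\textbf{Proper covers.} For a proper morphism $Y\to\Spec R$, let $J_Y$ be the image of the map
\[
\Hom_{\mathsf D(R)}(\RG(Y,\OO_Y),R)\longrightarrow \Hom_{\mathsf D(R)}(R,R)=R
\]
induced by $R\to\RG(Y,\OO_Y)$. Theorem \ref{C} asserts that one power of $\s$ lies in $J_Y$ for all surjective $Y$.

The complex $\RG(Y,\OO_Y)$ has bounded, finitely generated cohomology and commutes with flat base change. So the formation of $J_Y$ commutes with flat base change to Noetherian rings. Also, a morphism $Z\to Y$ over $R$ gives an inclusion $J_Z\subseteq J_Y$. Finally, every proper surjection onto an integral Noetherian scheme restricts to an alteration: take the reduced closure of a closed point of the generic fibre.

At primes of residue characteristic zero, we use a well-known splitting argument; compare \cite[Section 2]{Bh12}.

\begin{lemma}\label{zero}
Assume that $R$ is a domain containing $\QQ$. Then there is an integer $N$ such that $\s^N\subseteq J_Y$ for every proper surjective morphism $Y\to\Spec R$.
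\end{lemma}

\begin{proof}
Let $X\to\Spec R$ be as in (F4). The ideal $J_X$ is the unit ideal at every regular prime, so it contains some power $\s^N$. It suffices to show that $J_X\subseteq J_Y$.

Choose a closed subscheme $Z$ of $Y\times_RX$ such that $g\colon Z\to X$ is an alteration, and put $\mathcal A=\mathbf Rg_*\OO_Z$. This complex is perfect because $X$ is regular. Multiplication on $\mathcal A$, followed by the trace, gives a map
\[
\mathcal A\to\mathbf R\mathcal{H}om_X(\mathcal A,\mathcal A)\to\OO_X .
\]
Its composition with $\OO_X\to\mathcal A$ is a global function on the integral scheme $X$. At the generic point this function equals $\deg g$, so it is a unit. Hence $\RG(X,\OO_X)\to\RG(Z,\OO_Z)$ has a left inverse, and $J_X\subseteq J_Z\subseteq J_Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Assume first that $R$ is a normal domain. Choose $N$ large enough for Theorem \ref{B}. If $R\otimes\QQ\neq0$, choose it also large enough for Lemma \ref{zero} applied to $R\otimes\QQ$. Let $Y\to\Spec R$ be proper and surjective. We check the inclusion $\s^N\subseteq J_Y$ at each prime $\q$.

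If the residue field at $\q$ has characteristic zero, then $R_\q$ is a localisation of $R\otimes\QQ$, and Lemma \ref{zero} applies.

Otherwise, $S=\widehat{R_\q}$ is a complete normal local domain of residue characteristic $p>0$. Put $Y_S=Y\times_R\Spec S$, and choose a closed subscheme $Z\subseteq Y_S$ which is an alteration of $\Spec S$. By (F5), the structure map of the big Cohen-Macaulay algebra $B=\widehat{S^+}$ factors as
\[
S\to\RG(Y_S,\OO_{Y_S})\to\RG(Z,\OO_Z)\to B .
\]
Let $c\in\s^N$. By Theorem \ref{B} and Lemma \ref{basic}, there is an $S$-linear map $B\to S$ sending $1$ to $c$. Composing, we get $c\in J_{Y_S}=J_YS$. Faithful flatness gives $c\in J_YR_\q$.

Now let $R$ be any reduced ring as in the theorem, and put $\overline Y=Y\times_R\Spec\overline R$. Apply the case just proved to the factors of $\overline R$. By \ref{normalisation}, we obtain an integer $N$, independent of $Y$, such that every $c\in\s^N$ is the image of $1$ under some map $\RG(\overline Y,\OO_{\overline Y})\to\overline R$. For $c'\in\cc$, the composition
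\[
R\to\RG(Y,\OO_Y)\to\RG(\overline Y,\OO_{\overline Y})\to\overline R\xrightarrow{\ c'\ }R
\]
is multiplication by $cc'$. Thus $\cc\,\s^N\subseteq J_Y$, and $\cc$ contains a power of $\s$.

For the last assertion of the theorem, take $Y=\Spec T$.
\end{proof}
\end{chunk}

\begin{chunk}
\textbf{Extended plus closure.} Let $R$ be a domain of characteristic zero whose Jacobson radical contains a prime number $p$. An element $x\in R$ lies in the \textit{full extended plus closure} $I^\epf$ of an ideal $I$ if there is a nonzero $g\in R$ such that
\[
g^{1/n}x\in(I,p^t)R^+\qquad\text{for all } n,t\ge1 .
\]
The construction of the algebra $B$ in the next proof is due to Gabber.

\begin{proof}[Proof of Theorem \ref{D}]
We have $I^\epf\subseteq(I\overline R)^\epf$ and $\cc\cdot I\overline R\subseteq I$. So by \ref{normalisation} we may assume that $R$ is normal. Let $N$ be the integer from Theorem \ref{B}. Let $x\in I^\epf$, and let $g$ be as in the definition. Fix a maximal ideal $\q$ of $R$, and let $(S,\m)$ be the completion of $R_\q$. Then $p\in\m$, and the inclusion of domains $R\subseteq S$ extends to an inclusion $R^+\subseteq S^+$. Put
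\[
\Pi=\prod_{n\ge1}\widehat{S^+},\qquad w=(g^{1/n})_{n\ge1}\in\Pi,\qquad B=\Pi[w^{-1}].
\]
Ideals of $S$ are finitely generated, so extension of ideals commutes with this product.

We claim that $B$ is big Cohen-Macaulay. By (F5), some system of parameters is a regular sequence on $\widehat{S^+}$. Each of its elements remains a nonzerodivisor modulo the earlier ones on $\Pi$, and hence on $B$. It remains to see that $B\ne\m B$. If not, then $w^j\in\m\Pi$ for some $j$. Since $p\in\m$, we have $\widehat{S^+}/\m\widehat{S^+}=S^+/\m S^+$. Therefore $g^{j/n}\in\m S^+$ for every $n$. Choose a discrete valuation $v$ centred on $\m$ and extend it to $S^+$. The values of $v$ on $\m S^+$ are bounded below by a positive constant, while $v(g^{j/n})=jv(g)/n$ tends to zero. This contradiction proves the claim.

For every $t\ge1$ we have $p^t\in\m^t$, so $wx\in(IS+\m^t)\Pi$ and $x\in(IS+\m^t)B$. By Lemma \ref{basic}(1) and Theorem \ref{B}, we get $\s^Nx\subseteq IS+\m^t$. Intersecting over $t$ gives $\s^Nx\subseteq IS$. This holds for every maximal ideal $\q$, and so $\s^Nx\subseteq I$.
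\end{proof}
\end{chunk}

Finite Krull dimension is essential to our argument, since both (F1) and (F3) can fail without it. The conclusions of Theorems \ref{B} and \ref{C}, however, hold for regular rings of any dimension. We leave the following open.

\begin{question}
Do Theorems \ref{B} and \ref{C} hold for reduced quasi-excellent rings of mixed characteristic and infinite Krull dimension?
\end{question}

\end{document}
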